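# On Optimal Multi-Dimensional Mechanism Design without Symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time approximation scheme for the *optimal multi-dimensional mechanism design problem* with any number of bidders and any number of items. Values are independent, and each bidder is additive subject to her own matroid constraint. This includes additive bidders, unit-demand bidders and arbitrary demand bounds. We assume no symmetry and no tail condition. For every fixed $\epsilon>0$ we compute an exactly Bayesian incentive compatible mechanism with a $1-\epsilon$ fraction of the optimal revenue. The running time is polynomial in the size of the marginals, although each bidder may have exponentially many types. Only constant-factor approximations were known in this setting.

The proof rests on two structural results. The first creates symmetry where the input has none: each bidder's items can be given a constant number of colors so that averaging within colors nearly preserves feasibility. The second replaces allocations that are made rarely by allocations that are always small, which can be sold at posted prices.

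## 1 Introduction

Can a seller who knows the distribution of every bidder's value for every item compute an auction that earns 99% of the optimal revenue? For one item, Myerson [Mye81] describes the optimum exactly. For several items the optimum may need bundles and lotteries, and the linear program that describes it is exponentially large.

Daskalakis and Weinberg [DW12] gave the first approximation schemes for several bidders with demand constraints. They need either a constant number of items and identically distributed bidders, or a constant number of bidders with item-symmetric distributions. Their guarantee is additive for bounded values, and multiplicative under a monotone hazard rate. Cai, Daskalakis and Weinberg [CDW12] removed the symmetry, in time polynomial in the number of types. With independent values that number is exponential. Exact optimization is then #P-hard even for one additive bidder [DDT14, LLW26].

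Later work on independent values has gone in two directions. One obtains constant-factor approximations in increasing generality [CHMS10, BILW14, Yao15]. It reached matroid constraints in [CM16, CZ17], with polynomial-time algorithms in [COZ22]. The other obtains a $1-\epsilon$ fraction in special cases. Cai and Huang [CH13] treat identically distributed additive bidders with monotone hazard rates. Kothari et al. [KMS+19] treat one unit-demand bidder in quasi-polynomial time. Lin, Shi and Xie [LSX26] recently gave an efficient scheme for one additive bidder. We solve the following problem up to a factor $1-\epsilon$.

> **The BIC independent-values problem.** The input consists of $m$ matroids on $n$ items, given by independence oracles, and $mn$ distributions $\mathcal D_{ij}$, given as lists of nonnegative rational values and their probabilities. The values $v_{ij}\sim\mathcal D_{ij}$ are independent. Bidder $i$ values a set at the largest total value of a subset that is independent in her matroid. Output a Bayesian incentive compatible (BIC), interim individually rational mechanism of maximum expected revenue. Call this revenue $\mathrm{OPT}$.

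**Theorem 1.** *For every fixed $\epsilon>0$ there is a randomized polynomial-time algorithm for the BIC independent-values problem whose output, with probability at least $0.99$, has revenue at least $(1-\epsilon)\mathrm{OPT}$.*

**Remark 1.**

- The output is always exactly BIC and ex-post individually rational. It runs in polynomial time and is feasible with probability 1.
- The benchmark ranges over all randomized mechanisms. The matroids and distributions may all differ.
- Uniform matroids give the demand constraints of [DW12]. That paper also allows correlation among items, which we do not.
- The exponent of the running time is an enormous function of $1/\epsilon$. We do not treat budgets or dominant strategies.

Section 2 fixes notation and Section 3 outlines the proof. Section 4 gives a relaxation. Sections 5 and 6 contain the structural results, and Section 7 builds the mechanism. The longer proofs are in the appendices.

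## 2 Preliminaries and notation

We may assume that the matroids have no loops and that each bidder receives an independent set. Let $\mathcal P$ be the set of nonnegative $m\times n$ matrices whose $i$th row lies in bidder $i$'s matroid polytope and whose column sums are at most 1. One can optimize over $\mathcal P$, and implement any of its points as a lottery over feasible allocations, in polynomial time [Sch03].

A *rule* maps profiles to $\mathcal P$. Its interim allocation is written $\bar X$. Allocations can always be lowered by discarding items. We drop the index $i$ when discussing one bidder.

**Parameters.** We use constants
$$\tfrac1\epsilon\ll\tfrac1\alpha\ll A\ll K\ll k\ll\tfrac1\delta\ll\tfrac1\theta\ll N\ll\tfrac1{\theta'}\ll M\ll K'\ll\kappa\ll A'\ll\tfrac1{\alpha'} .$$
Each after the first is a power of two, sufficiently large in terms of those before it.

The four nested pairs $(\alpha,\alpha')$, $(A,A')$, $(K,K')$, $(\theta,\theta')$ are chosen by the pigeonhole principle, as consecutive terms of a finite sequence. The length of a sequence depends only on earlier parameters. Each of its terms is fixed after all possible inner parameters for the preceding term.

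The letter $C$ denotes constants depending only on the parameters up to $k$, while $O(\cdot)$ hides absolute constants. A quantity is *negligible* if its expectation, summed over bidders, is $O(\epsilon^2\mathrm{OPT})$.

**Tools.** We use six known facts.

1. *(Efron–Stein [BLM13].)* Let $f$ be a convex nondecreasing function of independent $v_j\in[0,b]$, with subgradient $x(v)\in[0,1]^n$. Then $\operatorname{Var}f\le b\,\mathbb E[v\cdot x(v)]$.
2. *(Marton's inequality [BLM13, Ch. 8], applied to each conditional law.)* Let $\omega$ have independent coordinates and mutual information $I$ with $\mathcal H$. There is a copy $\omega'$ of $\omega$, independent of $\mathcal H$, such that $\mathbb E\sum_l f_l\mathbf 1[\omega_l\ne\omega'_l]\le(2I\,\mathbb E\sum_lf_l^2)^{1/2}$ whenever the $f_l\ge0$ are functions of $\omega$ alone or of $\omega'$ alone.
3. *(Hypercontractivity [O'D14, Ch. 10].)* On a product of finite spaces with atoms of probability at least $1/N$, let $\mathsf T$ resample each coordinate with probability $\alpha$. There is $c_0=c_0(N,\alpha)>0$ with $\mathbb E(\mathsf Tf)^2\le(\mathbb Ef)^{1+c_0}$ for all $0\le f\le1$.
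4. *(Exchange [Mur03].)* Let $F(S)$ be the largest weight that matroid-constrained bidders with fixed item weights obtain from $S$. This function is $M^\natural$-concave. Put $\mathrm{loss}(S)=F([n])-F([n]\setminus S)$. If $|S|=|S'|$ and $j\in S\setminus S'$, some $j'\in S'\setminus S$ satisfies $\mathrm{loss}(S)+\mathrm{loss}(S')\ge\mathrm{loss}(S-j+j')+\mathrm{loss}(S'+j-j')$.
5. *(Weak regularity [FK99].)* Given a bounded tensor of fixed order and a fixed accuracy, one can compute in randomized polynomial time a partition of the indices into a constant number of parts, such that the tensor and its block averages have the same integral over every product set, to that accuracy. Weighted indices are handled by repetition. Copies need not be separated, because the integral is linear in each factor.
6. *([AB99].)* A class of $[0,1]$-valued functions of bounded pseudo-dimension has Rademacher complexity tending to 0 with the sample size, uniformly over samples.

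**Arrays.** Let $\Lambda>m$ be a sufficiently large prime of polynomial size. An *array* consists of $\Lambda$ independent types of each bidder, called her *rows*. Its *columns* are the pairs $(a,b)\in\mathbb Z_\Lambda^2$. Column $(a,b)$ is the profile in which bidder $i$ has row $a+ib$.

- **(P1)** The $\Lambda$ columns through a row contain independent opponents, and a column shares a row with at most $m\Lambda$ columns. So if a rule is applied to every column, averages of a $[0,1]$-valued quantity over a row (given its type) or over all columns have standard deviation at most $\sqrt{m/\Lambda}$.
- **(P2)** Insert the true profile into a uniformly random column of a fresh array. Compute allocations for all columns from the array alone, and implement the true column. Given the array and a bidder's row, the true column is uniform among the columns through that row. Her expected allocation is therefore the row average.

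## 3 Overview of our Approach

**A Relaxation.** We sort a bidder's values into three main kinds. A few are large, and we call them *jumps*. Many are small; these *base* values concentrate and can be collected by a fee. The *spare* values lie so low in their distributions that they seldom win. Our relaxation has no incentive constraints for base and spare values, and credits them in full.

There are two complications. First, which values are spare depends on the solution, so we search for a self-consistent choice. Second, a bidder can hide a jump and take the item as part of her base bundle. The base allocation must therefore be capped for every report. Theorem 2 shows that such caps cost little.

**Structural Result 1: Creating Symmetry.** The relaxation has different caps for each of polynomially many jump patterns. A bidder could pick the pattern whose caps best fit her base values, and concentration would not survive this choice. We need a constant number of cap vectors. The averaging in [DW12] uses symmetries of the prior, and we have none. Theorem 3 finds approximate symmetries, using the exchange property of matroids.

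**Structural Result 2: Spreading.** An item offered at a posted price with very small probability leaves almost no rent, if the price is chosen well. The relaxation may instead allocate a spare item in full on a rare event. Theorem 4 converts the second kind of allocation into the first.

**From Menus to Truly BIC.** These steps give menus that can be served feasibly while bidders nearly get their favorite options. Theorem 5 discounts the prices and runs VCG on an array. This adapts the replicas and rebates of [HKM11, DW12] to exponentially many types.

Several other ingredients have precedents. Separating rare high values goes back to [LY13, BILW14], and selling them by exclusive offers to [BGN17]. Per-item ceilings appear in [KMS+19]. A gap between low and high values, followed by a grouping of items, is used for one additive bidder in [LSX26]. Spreading is related to the treatment of rarely used edges in stochastic matching [BDH20, SM26]. We also use round-or-cut [CFLP00], weight bands [GP13] and conditioning to remove correlation [RT12].

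## 4 A Polynomial-Size Relaxation

### 4.1 Scales and layers

Lemma 1 below supplies numbers $g_{ij}$ and $\rho_{ij}$. Put $H_{ij}=\rho_{ij}/(\alpha g_{ij})$, and call values above $H_{ij}$ *tails*. Let $\mathcal D^\circ$ be the prior conditioned on having no tails. Let $V_{ij}(u)$ be its nonincreasing quantile function, with $V_{ij}(u)=0$ for $u>1$. Quantiles inside an atom are drawn at random. Define
$$\Theta=\sum_{ij}\rho_{ij}+\max_{q\in\mathcal P}\sum_{ij}\int_0^{q_{ij}}V_{ij}.$$

**Lemma 1.** *One can compute $g_{ij}\ge1/(10mn)$, with row and column sums at most $1/5$, and $\rho_{ij}\ge g_{ij}V_{ij}(g_{ij})$, such that:*

- *$r\Pr[v_{ij}\ge r]\le\rho_{ij}$ for all $r>\rho_{ij}/g_{ij}$;*
- *$\sum\rho_{ij}=O(\mathrm{OPT})$ and $\Theta=O(\log(1/\alpha))\,\mathrm{OPT}$.*

The proof is in Appendix A. Thus $O(\alpha\Theta)$ is negligible. Each bidder and each item has a tail with probability at most $\alpha$, and all other values are at most $\mathrm{poly}(m,n)\,\Theta$.

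A *rate table* $\xi$ assigns a number in $[0,1]$ to each non-tail value of each pair $(i,j)$, subject to $(\mathbb E_{\mathcal D^\circ}\xi_{ij})_{ij}\in2\mathcal P$. Fix one, and put
$$q_{ij}=q_{ij}(\xi)=g_{ij}+\mathbb E_{\mathcal D^\circ}\xi_{ij},\qquad Q_{ij}=Aq_{ij},\qquad\mu_i=\sum_j\int_0^{Q_{ij}}V_{ij},\qquad\tau_i=\mu_i/K'.$$
Then $q\in3\mathcal P$ and $\sum_i\mu_i\le3A\Theta$. So $\mu/K$, $\mathrm{poly}(K)\mu/\sqrt k$ and $C\sqrt\delta\,\mu$ are negligible.

A *level* is a pair $e=(j,d)$ with $d\ge1$ and $u_e:=2^dq_j<2$. For any rate table $\xi'$ put $b_e(\xi')=\int_{u_e/2}^{\min(u_e,1)}\xi'_j(V_j(u))\,du$, and write $b_e=b_e(\xi)$. Note that $\sum_db_{(j,d)}\le q_j$. Choose $(A,A')$ so that
$$\sum_{e:\,A<2^d\le A'}b_eV_j(u_e/2)+\sum_jq_j\big(V_j(Aq_j)-V_j(A'q_j)\big)\quad\text{is negligible.}\tag{1}$$
This is possible because these quantities sum to at most $6\Theta$ over all bidders and all disjoint ranges $(A,A']$.

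A non-tail value is *spare* if its quantile exceeds $Q_j$. The other non-tail values have expected sum $\mu$, and are classified by size:

| kind | solo | high gap | jump | low gap | base |
|---|---|---|---|---|---|
| value | $\ge K'\mu$ | $(K\mu,K'\mu)$ | $[\mu/K,K\mu]$ | $(\tau,\mu/K)$ | $\le\tau$ |

Choose $(K,K')$ so that the sum of the gap values is negligible.

We generate each value from independent *layers*, one per kind, ordered from tail down to spare. A layer is present with the probability of its kind conditioned on no higher kind, and then carries a value of that kind. The true value is that of the highest layer present, which we call *visible*.

Ignoring the tail layer gives $v^\circ\sim\mathcal D^\circ$. Let $s_j$ and $w_j$ be the base and spare layers, equal to 0 if absent. Let $p_j$ be the probability that the jump layer is present. A type is *clean* if it has no tail, solo or high gap layer; this has probability $1-O(\alpha)$.

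We have $p_j\le2Q_j$ and $\sum_jp_j\le2K$. Also $\sum_j\mathbb Es_j\le4\mu$: conditioning at most doubles the base mean, except on at most $2K'$ items, each of which contributes at most $\tau$.

We now reclassify some jumps as low gaps, at negligible cost, and set $p_j=0$ on their items:

- those on items with $\mathbb Es_j>k\mu p_j$, which have total probability at most $4/k$;
- those on items with $\theta'<p_j<\theta$, for a pair $(\theta,\theta')$ chosen by pigeonhole;
- those on items with $p_j\le\theta'$, if the bidder's total probability on such items is below $\theta$.

Each remaining jump item is *heavy* ($p_j\ge\theta$) or *light* ($p_j\le\theta'$).

Split each jump layer into $k$ equally likely quantile intervals, called buckets. The *label* $T$ lists the items whose jump layer is present, with their buckets. For $j\in T$, let $T_j$ be the lowest value of the bucket, rounded down to a multiple of $\mu/k$. Let $\mathrm{wd}(T)$ be the sum over $j\in T$ of the highest value of the bucket minus $T_j$. Its mean is $O(K^2\mu/k)$, which is negligible.

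Finally, let $o=(j,v_j)$ if exactly one solo layer is present, and $o=\emptyset$ otherwise. The variables $o,T,s,w$ are independent.

### 4.2 The program

Put $t_j=V_j(MQ_j)$ and $\pi_j=\min\{\epsilon^2H_j,\max(K\mu,V_j(Q_j))\}$. Spare values are at most $\pi_j$. Solos and tails are at least $\pi_j$.

A *plan* specifies the following for each bidder.

- *Ceilings* $Y_j\in[0,1]$, with $Y_j=0$ when $V_j(Q_j)>K\mu$.
- For each label with $|T|\le k$: *caps* $a_j(T)\in[0,Y_j]$ for all items $j$, a price $P(T)\ge0$, and a utility $U(T)\ge0$. These are zero for larger labels.
- *Lotteries* $\ell_j:\mathbb R_+\to[0,1]$. These are nondecreasing right-continuous step functions, with steps only at $\pi_j$ and at larger support points. They are zero below $\pi_j$, at least $Y_j$ from $\pi_j$ on, and equal to $Y_j$ on $[\pi_j,\min(K\mu,H_j)]$.

A lottery has rent $R_j(r)=\int_0^r\ell_j$ and price $\Pi_j(r)=r\ell_j(r)-R_j(r)$. We write $R(o)$ and $\Pi(o)$ for these at $o$, and set them to zero if $o=\emptyset$.

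The gain of label $T$ from imitating $\tilde T$ is measured by
$$\mathrm{viol}(T,\tilde T)=\sum_{j\in T}T_ja_j(\tilde T)+\sum_{j\in\tilde T\setminus T}t_ja_j(\tilde T)-P(\tilde T)-U(T).$$
For a second rate table $\xi'$, the program $\mathrm{Rel}(\xi,\xi')$ requires
$$U(T)\ge R_j(T_j)\quad(j\in T,\ |T|\le k),\tag{2}$$
$$\sum_i\sum_{|T|,|\tilde T|\le k}\Pr[T]\prod_{j\in\tilde T\setminus T}p_j\cdot\mathrm{viol}(T,\tilde T)_+\le\Theta M^{-1/3},\tag{3}$$
$$\mathbb E\big[a_j(T)\mathbf 1(j\in T)\big]\le2q_j(\xi').\tag{4}$$

Feasibility enters through the *first market*. A rule in this market sees every bidder's $(o,T,s,w)$. It divides the allocation of each pair $(i,j)$ among the following *lots*.

| lot | available when | value | weight | bound on its allocation $X$ |
|---|---|---|---|---|
| solo | $o=(j,r)$ | $r$ | value | $\mathbb E[X\mid o]\le\ell_j(r)$ |
| jump | $j\in T$ | $T_j$ | value | $\mathbb E[X\mid T]\le a_j(T)$ |
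| base | $j\notin T$ | $s_j$ | $\epsilon\cdot$value | $\mathbb E[X\mid o,T,s]\le a_j(T)$ |
| filler $e=(j,d)$, $2^d>A$ | $w_j$ has quantile in $(u_e/2,u_e]$ | $V_j(u_e/2)$ | $\epsilon\cdot$value | $\mathbb EX\le b_e(\xi')$ |

Filler $e$ is available with probability at most $u_e$. The fillers have total expected value at most $2\Theta$ whenever $\mathbb EX_e\le u_e/2$ for all $e$: charge half of $\mathbb EX_e$ to the quantiles in $(u_e/4,u_e/2]$. The other lots are worth at most $v^\circ$, so their total value is at most $\Theta$.

Let $\Phi$ be the largest expected weight of a rule in the first market. The *objective* of the plan is
$$\Phi-\sum_i\mathbb E\big[(1-\epsilon)(P(T)+\Pi(o))+U(T)+R(o)\big]+\epsilon\sum_{ij}\mathbb E\big[\Pi_j(v_j)\mathbf 1(v_j>H_j)\big].\tag{5}$$
It models $\epsilon$ times the revenue, minus the bidders' regret. The last term is at most $\Theta$. So for a plan of nonnegative objective, the expectations of $P,\Pi,U,R$ sum to $O(\Theta)$.

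**Theorem 2.** *For one of the pairs $(\alpha,\alpha')$ there is a rate table $\xi^*$ such that, for every $\xi$, the program $\mathrm{Rel}(\xi,\xi^*)$ has a plan of objective at least $\epsilon\,\mathrm{OPT}-O(\epsilon^2\mathrm{OPT})$.*

The proof is in Appendix B.

### 4.3 Solving the program

**Lemma 2.** *With high probability, one can compute in polynomial time a pair $(\alpha,\alpha')$, a table $\xi$, and a plan for $\mathrm{Rel}(\xi,\xi)$ of objective at least $\epsilon\,\mathrm{OPT}-O(\epsilon^2\mathrm{OPT})$.*

*Proof.* Write the first market on an array whose rows are triples $(o,T,s)$, with fresh $w$ in every column. Impose the base bounds row by row. Impose the others as averages over all columns; for example, the average of $X\cdot\mathbf 1[\text{label}=T]$ is at most $\Pr[T]a_j(T)$.

By (P2), the expected optimum is at most $\Phi$. By (P1), it is at least $\Phi-\mathrm{poly}\cdot\Theta/\sqrt\Lambda$: apply the best rule to each column and discard the excess. The optimum is bounded by $\mathrm{poly}\cdot\Theta$ and is Lipschitz in the bounds with such a constant. By Hoeffding's inequality on a grid, its average over polynomially many arrays is within $\alpha\Theta$ of $\Phi$ for all plans and all $\xi'$.

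This replaces $\mathrm{Rel}(\xi,\xi')$ by a linear program that can be solved in polynomial time. Its value $f_\xi(\xi')$ is concave in $\xi'$. It is also $\mathrm{poly}\cdot\Theta$-Lipschitz, since a smaller right-hand side is met by lowering caps and allocations.

Run online projected gradient ascent [Zin03] over rate tables, using $f_{\xi_l}$ as the payoff function at the $l$th iterate $\xi_l$. After polynomially many rounds, the average of $f_{\xi_l}(\xi_l)$ is at least the average of $f_{\xi_l}(\xi^*)$ minus $\alpha\Theta$. Return the best iterate over all pairs $(\alpha,\alpha')$, and apply Theorem 2. ∎

We fix this plan from now on.

## 5 Symmetry Theorem

**Bands.** Choose a random residue modulo $1/\alpha$, and delete the lots whose value $r$ has $\lfloor\log_{1/\alpha}r\rfloor$ equal to that residue. This loses an $\alpha$ fraction of the value in expectation, and we fix a residue that does no worse. The remaining values fall into *bands*. Values in one band differ by a factor at most $W=\alpha^{-1/\alpha}$, and consecutive bands are separated by a factor $1/\alpha$. Apart from fillers, a band contains at most one kind of lot of each bidder.

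**Lemma 3.** *Given a separate rule for each band, one can lower their allocations so that the sum lies in $\mathcal P$, losing an $O(\alpha)$ fraction of the total value.*

*Proof.* Sample an integral allocation in each band, and add the bands from the top. An element already kept forces at most two deletions from each later band, one for the bidders' matroids and one for the supply. These deletions are worth at most $2(\alpha+\alpha^2+\cdots)$ times its value. Take expectations. ∎

**Colors.** We color each bidder's light items. A color records at least the $k$ possible values of $T_j$, together with $Y_j$, $t_j/\mu$, $V_j(Q_j)/\mu$ and $\min(\pi_j/\mu,K)$ rounded to multiples of $\delta$.

The *class* $\sigma$ of a label with $|T|\le k$ is obtained by replacing each light item by its color. A class, and each label in it, is *common* if the class has probability at least $1/N$.

To *redraw* a set of items, replace each light item by an independent item of the same color, chosen with probability proportional to $p$. Define $\bar P(T)$ and $\bar U(T)$ by averaging over a redraw of $T$. For a jump item $j$, define $\bar a_j(T)$ by averaging over a redraw of $T\cup\{j\}$. Redraws with a repeated item contribute zero.

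For $j\notin T$, the number $\bar a_j(T)$ depends on $T$ only through its class, and we write $\bar a_j(\sigma)$. We set this to zero for a heavy item that belongs to $\sigma$.

**Theorem 3.** *With high probability, one can compute in polynomial time colorings with at most $\delta N$ classes per bidder such that the following hold.*

*(a) Let $\Delta$ be the largest positive part of $\mathrm{viol}$ over pairs of common labels, computed from $(\bar a,\bar P,\bar U)$. Then $\Delta$ is negligible, and $\bar U(T)\ge R_j(T_j)-C\delta\mu$ for common $T$ and $j\in T$. The means of $\bar P$ and $\bar U$ exceed those of $P$ and $U$ negligibly. The surcharge $\sum_{j\in T}(V_j(Q_j)-t_j)\bar a_j(T)$ is negligible.*

*(b) The sum over jump items of $\mathbb Es_j\cdot\big(\mathbb E[a_j(T)\mathbf 1(j\notin T)\mid\sigma]-\bar a_j(\sigma)\big)_+$ is negligible.*

*(c) Replacing $a$ by $\bar a$ in the bounds on jump lots lowers the sum, over bands, of the optimal weight within the band by a negligible amount.*

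The proof is in Appendix C. A label fails to be common with probability at most $\delta+2K/k$, so the jump and base values of such labels are negligible.

## 6 Spreading Rare Allocations

Call $j$ a *base item* if $V_j(Q_j)\le\tau$. Put $s'_j=\max(s_j,w_j)\le\tau$ on base items and $s'_j=0$ elsewhere.

Put $\hat a=(\bar a-\delta)_+$, so that $\hat a_j\le Y_j$. On base items let $y_j(\sigma)=\hat a_j(\sigma)$ if $p_j>0$, and $y_j(\sigma)=Y_j$ if $p_j=0$. On other items let $y_j(\sigma)=0$. Put $\gamma_d=2^{-c_0d/2}$, with $c_0$ from Fact 3.

In the *second market* a type is $(o,T,s')$, and every interim bound must hold for every type.

- Solo lots are as before.
- If $o=\emptyset$ and $T$ is common, there are jump lots with caps $\hat a_j(T)$, and base lots of weight $\epsilon s'_j$ with caps $y_j(\sigma)$.
- Fillers with $2^d>A'$ are *always* available, with their old weights. They must satisfy $X_e\le\kappa\gamma_du_e$ at every profile and $\bar X_e\le\kappa Nb_e$ at every type.

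**Theorem 4.** *The second market has a rule of weight at least $\Phi-O(\epsilon^2\mathrm{OPT})$.*

The main step is the next lemma, proved in Appendix D.

**Lemma 4.** *For all $W,k,\zeta>0$ there are $\kappa,\gamma>0$ with the following property. Consider a market with weights in $[0,W]$. Each bidder has fillers that are always available, and in addition one of the following:*

- *a random label, which determines at most $k$ lots and their interim caps;*
- *base lots with independent weights, whose interim caps depend only on a state $\sigma_i$.*

*Labels, base weights and states are independent. Suppose that $X^*$ obeys the caps and $\mathbb E[X^*_e\mid\sigma]\le b_e(\sigma)$, where the $b_e(\sigma)$ on each pair $(i,j)$ sum to at most $\gamma$. Then some rule obeys the caps, always has $X_e\le\kappa b_e(\sigma)$, and loses weight at most $\zeta\mathfrak m$ relative to $X^*$. Here $\mathfrak m$ is $\sum_e\mathbb Eb_e(\sigma)$ plus the expected number of other lots of positive weight.*

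*Proof of Theorem 4.* Delete the fillers with $2^d\le A'$, which is negligible by (1). Split into bands and apply Theorem 3(c). Then lower the jump caps to $\hat a$, and remove the jump lots of labels that are not common.

Fix a band. For each bidder with base lots in it, replace $(o,T)$ in the input of the rule by a fresh draw from the same class $\sigma_i$. The input has the same law as before. By Theorem 3(b), cutting her interim base allocation to $y(\sigma_i)$ loses a negligible amount over all bands.

We may take $\sigma_i$ to be conditioned on being common. To do so, feed the rule an uncommon label with its original probability, and give a bidder whose true label is uncommon a fresh common $\sigma_i$. In both cases discard her base lots.

Next resample each $\sigma_i$ with probability $\alpha$, discarding that bidder's base lots when this happens. The function $f(\sigma)=\mathbb E[X_e\mid\sigma]/u_e$ lies in $[0,1]$, because availability is independent of $\sigma$. Its mean is at most $b_e/u_e\le2^{-d}$. Resampling turns it into $\mathsf Tf$, and Fact 3 gives
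$$\mathbb E\big[\mathsf Tf\cdot\mathbf 1(\mathsf Tf>\gamma_d)\big]\le(\mathbb Ef)^{1+c_0}/\gamma_d\le\gamma_d\,\mathbb Ef.$$
Discard $e$ whenever $\mathsf Tf>\gamma_d$. Since $2^d>A'$, the loss is negligible. The new conditional means satisfy $b_e(\sigma)\le\gamma_du_e$ and $\mathbb Eb_e(\sigma)\le b_e$, and their sum on a pair is as small as we wish.

Scale the band's values into $[1,W]$ and apply Lemma 4 with $\zeta=\alpha/A$. After undoing the scaling, the numbers $\mathfrak m$ sum to $O(A\Theta)$ over the bands, so the loss is negligible. A bidder's type affects $\sigma$ only through $\sigma_i$. Her interim allocation of $e$ is therefore at most $\kappa\max_{\sigma_i}\mathbb E[b_e(\sigma)\mid\sigma_i]\le\kappa Nb_e$.

Merge the bands by Lemma 3. Discard the jump and base lots when $o\ne\emptyset$, at cost $O(\mu/K')$. Raising $s$ to $s'$ only adds weight. ∎

## 7 Efficient Truthful Mechanisms

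A *menu* $\Gamma_i$ is a polytope of options $(x,p)\in\mathbb R^n_+\times\mathbb R_+$ that contains $(0,0)$. Ours will be projections of polytopes with polynomial-time separation oracles. Let $u_i(v)=\max_{(x,p)\in\Gamma_i}(v\cdot x-p)$.

The *score* of the menus is the maximum of
$$\sum_i\mathbb E\big[v_i\cdot\bar X_i(v_i)-(1-\epsilon)p(v_i)-u_i(v_i)\big]$$
over rules $X$ and choices $(x(v_i),p(v_i))\in\Gamma_i$ with $\bar X_i(v_i)\le x(v_i)$. By convexity, the rule and the choices may use the layers as auxiliary randomness.

### 7.1 Menus of high score

**Base prices.** Write the second market on an array, with all interim bounds imposed row by row. By (P1) and (P2), inserting the true profile gives a rule $X^{\rm II}$ of nearly optimal weight. Let $x_\sigma(s')$ be its interim base allocation given $o=\emptyset$, class $\sigma$ and $s'$.

Draw an array and a row of the bidder. Give that row $o=\emptyset$ and a random label of class $\sigma$. Consider the optimum of all terms of the objective except this row's base lots. Let $\mathrm{cost}(x)$ be $\Lambda/\epsilon$ times its decrease when the row's base lots must average $x$. This function is convex and nonnegative, and does not depend on the row's $s'$. The linear program gives the row a maximizer of $s'\cdot x-\mathrm{cost}(x)$.

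Sample $\Lambda$ such functions and define
$$\mathrm{cost}_\sigma(x)=\min\Big\{\tfrac1\Lambda\sum_l\mathrm{cost}_l(x_l):\tfrac1\Lambda\sum_lx_l=x\Big\},\qquad S_\sigma(s')=\max_x\big(s'\cdot x-\mathrm{cost}_\sigma(x)\big).$$
The average $\hat x_\sigma(s')$ of the $\Lambda$ maximizers attains $S_\sigma(s')$. In expectation it is within $\Lambda^{-1/2}$ of $x_\sigma(s')$ in each coordinate. Let $\mathrm{fee}_\sigma$ be a sample estimate of $\mathbb ES_\sigma$. With high probability these sampling errors are negligible.

By Fact 1, $\operatorname{Var}S_\sigma\le\tau\,\mathbb E[s'\cdot\hat x_\sigma]$. A bidder has at most $N$ common classes, each of probability at least $1/N$. By Cauchy–Schwarz, $Z=\max_\sigma(S_\sigma(s')-\mathrm{fee}_\sigma)_+$ has total expectation $O(N^{3/2}\sqrt{A/K'}\,\Theta)$, up to sampling error. So $Z$ is negligible.

**Filler prices.** For $\eta\in\{2^{-2},\dots,2^{-2-\kappa N/\alpha}\}$, put $h_e=V_j(2\eta u_e)$ and $f_e=\kappa Nb_e/(\eta u_e)$. We offer up to $f_e$ units of item $j$ at price $h_e$ per unit. Since $2^d>A'$, we have $\eta u_e\ge Q_j$ and $\sum_df_{(j,d)}\le\alpha$.

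Let $\bar V_j(u)$ be the average of $V_j$ on $(0,u]$. The expected rent from these offers is
$$\sum_ef_e\,\mathbb E(v_j^\circ-h_e)_+=2\kappa N\sum_eb_e\big(\bar V_j(2\eta u_e)-V_j(2\eta u_e)\big)\le4\kappa N\sum_eb_e\big(\bar V_j(2\eta u_e)-\bar V_j(4\eta u_e)\big).$$
Summed over bidders and over $\eta$, this telescopes to at most $4\kappa N\sum_{ij}q_{ij}\bar V_{ij}(q_{ij})\le12\kappa N\Theta$. Fix an $\eta$ for which the rent is $O(\alpha\Theta)$.

**The menu.** Take the convex hull of $(0,0)$ and the following options.

- *Lotteries:* $\ell_j(r)$ units of one item $j$, at price $\Pi_j(r)$.
- *Bundles:* for a common label $\tilde T$ of class $\sigma$ and any $x$ of finite cost, the allocation $\hat a_j(\tilde T)$ on $\tilde T$ and $x_j$ off $\tilde T$, at price
$$\bar P(\tilde T)+\sum_{j\in\tilde T}(V_j(Q_j)-t_j)\hat a_j(\tilde T)+\mathrm{cost}_\sigma(x)+\mathrm{fee}_\sigma .$$

Allow any filler purchases to be added to any option, and call the result $\Gamma^\circ$. The final menu is $\Gamma=(1-3\alpha)\Gamma^\circ$.

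We need one rounding lemma, proved in Appendix E.

**Lemma 5.** *For every $\zeta>0$ there is $\gamma>0$ with the following property. Let $\tilde X$ have independent entries and mean $x\in\mathcal P$, each entry being a nonnegative constant plus a variable in $[0,\gamma]$. Then some $X\le\tilde X$ in $\mathcal P$ has $\mathbb E\|\tilde X-X\|_1\le3\zeta\|x\|_1$.*

**Lemma 6.** *The score of the menus $\Gamma_i$ is at least the objective (5) minus a negligible amount.*

*Proof.* Let $u$ be the utility function of $\Gamma^\circ$.

*Utilities without tails.* Let $\mathrm{err}$ be the sum of $\Delta$, $Z$, the filler rent, $\mathrm{wd}(T)$, the visible gap values, and $C\delta\mu$. It is negligible. We claim that for common $T$,
$$u(v^\circ)\le\bar U(T)+\sum_{j\text{ solo}}\big(R_j(v^\circ_j)+\pi_jY_j\big)+\mathrm{err}.\tag{6}$$

Consider a bundle $(\tilde T,x)$. A solo contributes at most $v^\circ_jY_j\le R_j(v^\circ_j)+\pi_jY_j$. On $\tilde T\setminus T$, the surcharge reduces a spare value to at most $t_j$, and base values contribute at most $k\tau$. On $T\setminus\tilde T$ we have $x_j\le\bar a_j(\tilde T)$. Base and spare values off $\tilde T$, net of cost and fee, contribute at most $Z$. What remains, apart from gap values and $\mathrm{wd}(T)$, is at most $\bar U(T)+\Delta$.

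A lottery gives utility at most $R_j(v_j^\circ)$. This is zero for a spare value, and is covered by Theorem 3(a) for a jump. For the other kinds it is covered by the remaining terms of (6). This proves the claim.

For other labels, (6) holds with $\bar U(T)$ replaced by $\sum_jT_j$ plus the least $\bar U$ of a common label. Also $\pi_jY_j\le K\mu$, and the expected number of solos is at most $1/K'$. Hence
$$\mathbb Eu(v^\circ)\le\mathbb E[U(T)+R(o)]+\text{negligible}.\tag{7}$$

*A rule without tails.* Split $X^{\rm II}$ into bands. In each band that contains base lots of a bidder, replace her label by a fresh label of the same class. The law of the input is unchanged, and her interim base allocation becomes $x_\sigma(s')$ in that band.

Mark each pair $(i,j)$ independently with probability $\alpha$. On marked pairs, give the rule a fresh copy of $w_j$ and discard the base lot. Replace $X_e$ by $X_e/(\alpha\eta u_e)$ if the pair is marked and the true $w_j$ lies in the top $\eta u_e$ fraction of its own law. Replace it by zero otherwise.

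In the first case $v^\circ_j\ge V_j(Q_j+\eta u_e)\ge h_e\ge V_j(u_e/2)$. The interim amount of $e$ is at most $f_e$. Given the rule's input, the new filler amounts have the old means and are independent across pairs. On each pair they total at most $\sum_{2^d>A'}\kappa\gamma_d/(\alpha\eta)$, which is arbitrarily small. So Lemma 5 restores feasibility in each band, and Lemma 3 merges the bands, both at negligible loss.

Every type buys the fillers she receives. A type with $o\neq\emptyset$ also takes her lottery. A type with $o=\emptyset$ and common $T$ takes the bundle $(T,\hat x_\sigma)$, with $\hat x_\sigma$ evaluated at the base vector given to the rule. Cutting her base allocation to fit this option costs at most $k\tau$ plus sampling error.

The mean of $\mathrm{cost}_\sigma(\hat x_\sigma)+\mathrm{fee}_\sigma$ is $\mathbb E[s'\cdot\hat x_\sigma]$, up to sampling error. So base lots and fillers add at least $\epsilon$ times their value to the score, which is their weight. By Theorem 4, Theorem 3(a) and (7), the score of $\Gamma^\circ$ on $\mathcal D^\circ$ is at least (5) without its last term, minus a negligible amount.

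*Tails.* Run the preceding rule on $v^\circ$. A bidder with a tail gives up that allocation and *claims* the item $j$ of her largest tail. She takes the lottery for $v_j$ and all fillers on $j$, scaled by $1-3\alpha$. The other bidders keep their scaled options.

For every pair $(i,j)$, with probability at least $1-\alpha$ no other bidder claims $j$, independently of $v^\circ$ and of bidder $i$'s type. So all the scaled amounts can be delivered exactly. As in (6),
$$u(v)\le u(v^\circ)+\sum_{j\text{ tail}}\Big(R_j(v_j)+\pi_j+\sum_df_{(j,d)}(v_j-h_{(j,d)})\Big).$$
A claimant's regret is thus at most $u(v^\circ)+\pi_j$, plus three times her other tails.

The first term totals $O(\alpha\Theta)$ plus a negligible amount, by (7) and independence. The second totals at most $\epsilon^2\sum\rho_{ij}$. For the third, write $\rho=\sum_j\rho_j$. The expected sum of her tails other than the largest is at most
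$$\int_0^\infty\Big(\sum_j\Pr[v_j>\max(r,H_j)]\Big)^2dr\le\int_0^\infty\min(\alpha,\rho/r)^2dr=2\alpha\rho.\tag{8}$$
So the regret is negligible. The claimants add $\epsilon$ times their prices to the score, which is at least a $1-O(\alpha)$ fraction of the last term of (5). ∎

### 7.2 From menus to truly BIC: Proof of Theorem 1

**Theorem 5.** *Given menus as above, there is a polynomial-time mechanism that is exactly BIC and ex-post individually rational, with revenue at least $\frac{1-\epsilon}\epsilon(\mathrm{score}-\epsilon^2\mathrm{OPT})$.*

*Proof.* Insert the reports into a random column of an array drawn from the prior. Choose a point of $\mathcal P$ for each column, and an option $(x,p)\in\Gamma_i$ for each row, with row average $\bar X\le x$. Do this so as to maximize
$$\sum_{\text{rows}}\big(v\cdot\bar X-(1-\epsilon)p\big),$$
breaking ties as a function of the array alone. Each row is charged $(1-\epsilon)p$ plus its VCG externality for this objective. Implement the true column.

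The feasible region does not depend on the reports. So for every array, truthful reporting maximizes a row's average utility, and this utility is nonnegative. By (P2) the mechanism is BIC.

For ex-post individual rationality, follow [DW12]: multiply the charge by the reported value of the set received, divided by $v\cdot\bar X$. If $v\cdot\bar X=0$, the charge is already zero. Expected payments do not change.

Apply the rule that attains the score to every column, and discard any excess over the options. Each support point $r$ of a marginal satisfies $r\Pr[v_{ij}=r]\le\mathrm{OPT}$, so $\sum\mathbb Ev_{ij}\le\mathrm{poly}\cdot\mathrm{OPT}$. By (P1), the expected optimum divided by $\Lambda$ is therefore at least
$$\mathrm{score}+\sum_i\mathbb Eu_i-\epsilon^2\mathrm{OPT}.$$
On the other hand, every row has $v\cdot\bar X-(1-\epsilon)p\le u_i(v)+\epsilon p$. So $\epsilon\sum_i\mathbb Ep\ge\mathrm{score}-\epsilon^2\mathrm{OPT}$. The externalities are nonnegative, and the bound follows. ∎

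*Proof of Theorem 1.* Lemmas 2 and 6 give menus of score at least $\epsilon\,\mathrm{OPT}-O(\epsilon^2\mathrm{OPT})$. Constructing them requires only the plan, the colorings, $\eta$, and the sampled costs and fees. Theorem 5 then gives revenue $(1-O(\epsilon))\mathrm{OPT}$. Rescale $\epsilon$. ∎

## A Proof of Lemma 1

Let $V^+_{ij}\ge V_{ij}$ be the quantile function of $\mathcal D_{ij}$. Go through all atoms in decreasing order of value. Add their probability, fractionally, to the corresponding pair, as long as the totals of its bidder and its item are below $1/10$.

Let $z_i$ and $z'_j$ be the values at which these totals reach $1/10$, or zero if they never do. Let $g_{ij}$ be the mass of the pair plus $1/(10mn)$, and let $\rho_{ij}=\max_{u\le g_{ij}}uV^+_{ij}(u)$.

If $r>\rho_{ij}/g_{ij}$, then $\Pr[v_{ij}\ge r]<g_{ij}$, and the first claim follows. Also $\sum z_i+\sum z'_j\le20\sum\rho_{ij}$.

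Let $u_{ij}$ attain $\rho_{ij}$. Visit the bidders in turn and let each buy at most one unsold item. Offer $j$ at price $V^+_{ij}(u_{ij})$ at random, so that the offer is made and is acceptable with probability $u_{ij}$. Given this event, with probability at least $3/5$ it occurs for no other pair with the same bidder or item. Hence $\sum\rho_{ij}\le\frac53\mathrm{OPT}$.

For $u\le g_{ij}$ we have $V_{ij}(u)\le\min(H_{ij},\rho_{ij}/u)$, which integrates to at most $\rho_{ij}(1+\ln\frac1\alpha)$. For $u>g_{ij}$ we have $V_{ij}(u)\le\max(z_i,z_j')$. It remains to bound $\sum\nu_{ij}$, where $\nu_{ij}=\int_0^{q_{ij}}\min(V^+_{ij},z_i)$ and $q\in\mathcal P$.

We use item prices and entry fees, as in [FGL15, CZ17]. Post the prices $\beta_j=\frac12\sum_i\nu_{ij}$ and visit the bidders in turn. Let $S_i$ be bidder $i$'s best surplus from the unsold items, with her values truncated at $z_i$. Charge an entry fee of half its conditional mean.

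By the correlation gap for matroids [Yan11], this mean is at least $\frac12\sum_{j\text{ unsold}}(\nu_{ij}-q_{ij}\beta_j)_+$. By Fact 1 and Chebyshev's inequality, the fee earns at least $(\mathbb ES_i-8z_i)/4$. Since $\sum_i(\nu_{ij}-q_{ij}\beta_j)_+\ge\beta_j$,
$$\mathrm{OPT}\ge\sum_j\beta_j\Pr[j\text{ sold}]+\tfrac18\sum_j\beta_j\Pr[j\text{ never sold}]-2\sum_iz_i .$$
So $\sum\nu_{ij}=2\sum\beta_j=O(\mathrm{OPT})$. ∎

## B Proof of Theorem 2

Fix an optimal mechanism. A bidder's interim outcomes, together with $(0,0)$, form a finite set of options. Their prices are nonnegative, since otherwise all her payments could be raised. Extend her utility $u$ and her allocation $x$ to all of $\mathbb R^n_+$ by letting her choose among these options. Then $u$ is convex and nondecreasing, with subgradient $x$. Put $\xi^*_j(r)=\mathbb E\,x_j(r,v_{-j})$. On non-tail values this is a rate table.

Call values above $H'_j=\rho_j/(\alpha'g_j)$ *deep*. Choose $(\alpha,\alpha')$ so that each of the following totals at most $\epsilon^4\mathrm{OPT}$:

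- (i) the payments of types that have a tail but no deep value;
- (ii) $\sum_j\rho_j\big(\xi^*_j(H'_j)-\xi^*_j(\epsilon^2H_j)\big)$.

This is possible because, along the sequence of pairs, the events in (i) are disjoint and the intervals in (ii) overlap at most twice.

### B.1 Ceilings and lotteries

For $|T|\le k$, let $u(T,s)$ be the mean utility of a clean type with label $T$ and base layer $s$. Let $U_0(T)=\mathbb E_su(T,s)$.

For $j\in T$, let $x_j(T,s)$ be her mean allocation, and put $a_j(T)=\mathbb E_sx_j(T,s)$. For $j\notin T$, let $x_j(T,s)$ count her allocation only when the base layer of $j$ is visible, and set it to zero if $\|s\|_1>8\mu$. By Fact 1, this last convention loses negligible base value.

Let $Y_j$ be the largest of the numbers $a_j(T)$ with $j\in T$ and $x_j(T,s)$ with $j\notin T$.

A clean type with value $r$ for item $j$ can imitate the type that defines $Y_j$, using her own low gap and spare layers. The jump and base values she lacks total at most $C\mu$ in expectation. So, conditionally on any label for the other items,
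$$\mathbb E\,u(r,v_{-j})\ge rY_j-C\mu.\tag{9}$$

Let $\bar x_j(r)$ be the mean of $x_j(r,v_{-j})$ over clean $v_{-j}$. Put $G=C\mu+\mathbb E[u\mid\text{clean}]$, so that $\sum_iG_i\le C\Theta$. Since $\bar x_j$ is nondecreasing, (9) gives $\int_0^\infty(Y_j-\bar x_j)_+\le G$.

At the steps where $\ell_j$ is not prescribed, put $\ell_j=\max(Y_j,\bar x_j)$. For solo and tail values $r$ it follows that
$$\Pi_j(r)\ge r\bar x_j(r)-\int_0^r\bar x_j-G,\qquad0\le r\big(\ell_j(r)-\bar x_j(r)\big)\le G.\tag{10}$$

Put $U_1(T)=U_0(T)-U_0(\emptyset)\ge0$, and define
$$P(T)=\sum_{j\in T}T_ja_j(T)+\mathrm{wd}(T)-U_1(T),\qquad U(T)=\max\Big(U_1(T),\max_{j\in T}R_j(T_j)\Big).$$
Convexity gives $P\ge0$, and (2) holds by definition.

We check that $U-U_1$ is negligible. If $R_j(T_j)>0$, then $\pi_j=\epsilon^2H_j$ and $R_j(T_j)=Y_j(T_j-\pi_j)$. Let $v^-_j$ be the largest of the low gap, base and spare layers. Let $\bar x_j(r\mid T)$ denote $\bar x_j(r)$ conditioned on the other jumps of $T$. Then
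$$U_1(T)\ge(T_j-\pi_j)\,\bar x_j(\pi_j\mid T)-\mathbb E(v^-_j-\pi_j)_+ .$$
We have $\mathbb E(v^\circ_j-\pi_j)_+\le\rho_j/\epsilon^2$ and $\Pr[T_j>\pi_j]\le\alpha/\epsilon^2$. By (9) at $r=H'_j$,
$$\mathbb E\big(Y_j-\bar x_j(\pi_j\mid T)\big)_+\le\bar x_j(H'_j)-\bar x_j(\pi_j)+G/H'_j .$$
So $\mathbb E[U-U_1]$ is at most the sum, over these items, of $\frac{\rho_j}{\epsilon^2}\big(\bar x_j(H'_j)-\bar x_j(\pi_j)+G/H'_j+\alpha/\epsilon^2\big)$. Increments of $\bar x_j$ are at most twice those of $\xi_j^*$, and $\rho_j/H'_j=\alpha'g_j$. By (ii) the sum is negligible.

### B.2 Base caps

Fix a label $\tilde T$, and write $x_j(s)=x_j(\tilde T,s)$. We construct random caps $y^*$ for the items outside $\tilde T$, and put $a_j(\tilde T)=\mathbb Ey^*_j$.

If $p_j=0$, let $y_j^*=Y_j$. Let $\mathcal L$ be the set of light items outside $\tilde T$ with $\mathbb Es_j\ge\mu p_j/k$, and put $S=\sum_{j\in\mathcal L}\mathbb Es_j$. If $S<\mu/k$, make $\mathcal L$ empty. On jump items outside $\mathcal L$, put $y^*_j=0$. Their base values total $O(K\mu/k)$.

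Suppose $\mathcal L$ is nonempty. Take constants $M\ll L_1\ll L_2\ll K'$. Below, $o(1)$ denotes errors that these choices make arbitrarily small in terms of $M$.

Draw $J_1,\dots,J_{L_2}$ independently from $\mathcal L$, with $\Pr[J_l=j]=\mathbb Es_j/S$. Draw $s^*$ from the base law, except that these coordinates are size-biased. Let $Z_0$ be $(x_j(s^*))_{j\in\tilde T}$ rounded to multiples of $1/M$. For $l\ge1$, let $Z_l$ be $x_{J_l}(s^*)$ rounded down to a multiple of $1/k$.

On distinct indices, $(s^*,J)$ has law $\Pr[s]\prod_l(s_{J_l}/S)$. Repetitions have probability $o(1)$. The sum $\sum_{j\in\mathcal L}s_j/S$ has mean 1 and variance at most $\tau/S$. So any of the indices can be summed out of this formula with total variation error $o(1)$. In particular, the law of $s^*$ is within $o(1)$ of the base law.

*Conditioning.* Let $\mathcal H_h=(Z_0,(J_l,Z_l)_{l\le h})$, and let $e_h$ be the entropy of $Z_{h+1}$ given $\mathcal H_h$ and $J_{h+1}$. By exchangeability, $e_h$ is nonincreasing. So some $h\le L_1$ has $e_h-e_{h+k}=o(1)$. Put $\mathcal H=\mathcal H_h$ and $\mathbf J=(J_{h+1},\dots,J_{h+k})$.

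Given $(\mathcal H,\mathbf J)$, compare the law of $(Z_{h+1},\dots,Z_{h+k})$ with the product of the laws of $Z_{h+l}$ given $(\mathcal H,J_{h+l})$. By the chain rule, the expected relative entropy is at most $k(e_h-e_{h+k})=o(1)$.

Also $\mathcal H$ and $\mathbf J$ have mutual information $o(1)$. Indeed, the indices after $h$ form many independent exchangeable blocks of length $k$. The information that $\mathcal H$ carries about all of them is at most the entropy of $(Z_0,\dots,Z_h)$.

Let $y^*_j$ be the largest $y$ with $\Pr[Z_{h+1}\ge y\mid\mathcal H,J_{h+1}=j]\ge1/k$, or zero if the condition has probability zero. Then $y^*_j\le Y_j$. By Pinsker's inequality, with probability $1-o(1)$,
$$\Pr\big[x_j(s^*)\ge y^*_j\text{ for all }j\in\mathbf J\ \big|\ \mathcal H,\mathbf J\big]\ge k^{-k}/2.\tag{11}$$
Moreover $Z_{h+1}$ exceeds its cap with probability at most $1/k$. By the formula for the joint law,
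$$\mathbb E\sum_{j\in\mathcal L}s_j^*\big(x_j(s^*)-y^*_j\big)_+=O(\mu/k).\tag{12}$$

*Coupling.* Given all of $J$, the vector $s^*$ has independent coordinates and $\mathcal H$ has bounded entropy. Apply Fact 2, and then redraw the size-biased coordinates of the copy from the base law. This gives a vector $s$ that has the base law, is independent of $\mathcal H$, and satisfies
$$\mathbb E\sum_js^*_j\mathbf 1[s_j\ne s^*_j]=o(\mu).\tag{13}$$
Here we used $\mathbb E\sum_j(s_j^*)^2\le\tau(4\mu+L_2\tau)$.

### B.3 The incentive constraint

Fix $T$ and $\tilde T$, and put $D=\tilde T\setminus T$ and $B=T\setminus\tilde T$. Let $u(T,D,s)$ be $u(T,s)$ with the values on $D$ raised to at least $t_j$. Let $U_0(T,D)$ be its mean. Write $T_j=t_j$ for $j\in D$. By convexity, for every $s$,
$$u(T,D,s)-u(\tilde T,s)\ge\sum_{j\in\tilde T}(T_j-\tilde T_j)x_j(\tilde T,s)+\sum_{j\in B}T_jx_j(\tilde T,s)-\mathrm{wd}(\tilde T)-k\tau.\tag{14}$$

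Let $B\cap\mathcal L$ consist of the first few indices of $\mathbf J$, with all other data of $T$ fixed. Given $J$, both utilities at $s^*$ are within $o(\mu)$ of their means in expectation, by Fact 1.

Average (14) over the event in (11). On that event, the first sum is determined by $Z_0$ up to $C\mu/M$, and the second is at least $\sum_{j\in B}T_jy^*_j$. Now average over $\mathcal H$, which is nearly independent of $\mathbf J$. We obtain
$$\mathrm{viol}(T,\tilde T)\le U_0(T,D)-U_0(T)+\mathrm{error},$$
where the error is nonnegative and has mean at most $C\mu/M$ over $\mathbf J$.

The weight of $(T,\tilde T)$ in (3) is at most $\prod_{j\in T\cup\tilde T}p_j$, and $p_j\le4k\Pr[J_1=j]$ on $\mathcal L$. So these errors contribute at most $C\Theta/M$ to (3).

For the remaining term, fix $T$ and put $\psi_j=p_j\mathbf 1[v^-_j\ge t_j]/\Pr[v^-_j\ge t_j]$. If $t_j>0$, the denominator is at least $(M-1)Q_j$. So $\psi_j$ has mean $p_j$ and variance at most $4p_j/M$. Let $\Psi=\sum_D\prod_{j\in D}\psi_j$, summed over sets of at most $k$ jump items outside $T$. Then $\operatorname{Var}\Psi\le C/M$.

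By monotonicity, $U_0(T,D)$ is at most the mean utility conditioned on $v^-_j\ge t_j$ for all $j\in D$. Hence
$$\sum_D\prod_{j\in D}p_j\,\big(U_0(T,D)-U_0(T)\big)\le\operatorname{Cov}(\Psi,u)\le\Big(\frac CM\cdot K\mu\,\mathbb E[v\cdot x\mid T,\text{clean}]\Big)^{1/2}.$$
The last step averages $u$ over everything except the $v_j^-\le K\mu$ on jump items, and applies Fact 1.

Every term on the left is nonnegative, and each $D$ arises from at most $C$ labels $\tilde T$. Summing over $T$ and over bidders gives at most $C\Theta/\sqrt M$. This proves (3).

### B.4 The objective

We define a rule for the first market. Replace each bidder's $s$ by the vector $s^*$ coupled to it in B.2 for her label. If $|T|>k$ or $\mathcal L$ is empty, keep $s$. Alter $s^*$ with probability $o(1)$ so that it has exactly the base law, and give no base lots in that event. Draw the missing layers and run the optimal mechanism. Its input has exactly the prior distribution.

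An item allocated at a spare value goes to its filler. A clean type with $|T|\le k$ also gets her jump lots, and gets her base lots thinned to $\min(x_j(T,s^*),y_j^*)$. A type that is clean apart from one solo gets that solo lot.

Since $y^*$ is independent of $s$ given $T$, the base bounds hold. The other bounds and (4) follow from the definitions, with $\xi'=\xi^*$.

Write $\mathrm{Fill}$ for the filler value, and $\mathrm{Base}$ for the base value that clean types receive in the optimal mechanism. By (10), (12) and (13), the objective is, up to negligible terms, at least $\epsilon$ times
$$\mathrm{Fill}+\mathrm{Base}+\sum_i\mathbb E\Big[\mathbf 1(|T|\le k)\Big(\sum_{j\in T}T_ja_j(T)-U_0(T)\Big)+\Pi(o)+\sum_{j\text{ deep}}\Pi_j(v_j)\Big].\tag{15}$$

It remains to bound the payments $v\cdot x-u$ by (15). The spare part of $v\cdot x$ is covered by $\mathrm{Fill}$, for all types at once. For the rest, put $m_j(v)=v_jx_j(v)-u(v)+u(0,v_{-j})\ge0$. By (10), its mean over clean $v_{-j}$ is at most $\Pi_j(v_j)+G$ when $v_j$ is solo or deep.

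- *Clean types.* These give $\mathrm{Base}$ and the first term in the expectation. The low gaps, the rounding, the labels with $|T|>k$ and the factor $\Pr[\text{clean}]$ cause negligible errors.
- *One solo, otherwise clean.* The payment is at most $m_j$ plus the other non-spare values. Solos have probability at most $1/K'$, so the excess over $\Pi(o)$ is negligible.
- *No tail, but a high gap or two solos.* The non-spare values of these types total at most the gap values plus $O(\mu/K)$.
- *A tail but no deep value.* These are negligible by (i).
- *A deep value.* Let $j$ be the largest deep value. The payment is at most $m_j$ plus the other non-spare values. By independence, and by (8) with $\alpha'$, the latter have mean $O(\alpha'(\mu+\rho\log\frac1{\alpha'}))$. For every fixed $v_{-j}$, the payment $m_j$ is a mixture of posted prices, so $\mathbb E[m_j\mathbf 1(v_j\text{ deep})]\le\rho_j$. Hence the $v_{-j}$ that are not clean contribute $O(\alpha\rho_j)$. The clean ones contribute $\Pi_j(v_j)$, up to $\alpha'G$ in total.

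So (15) is at least $\mathrm{OPT}$ minus a negligible amount. ∎

## C Proof of Theorem 3

Given the heavy part of $T$ and the buckets, its light items are independent draws proportional to $p$, up to total variation $C\theta'/\theta$. In this model, $a$ is a bounded number of tensors of order at most $k+1$, and $\bar a$ consists of their block averages. The errors from this identification, including repeated items, are far below $\delta$, and we absorb them. Put
$$\langle f,f'\rangle=\mathbb E\Big[\mathbf 1(|T|\le k)\Big(\sum_{j\in T}f_j(T)f_j'(T)+\sum_{j\notin T}p_jf_j(T)f_j'(T)\Big)\Big].$$

Fix a rapidly growing function $\Upsilon$. Start from the coloring of Section 5, and refine it repeatedly by Fact 5. When the current coloring has $\chi$ colors, choose the accuracy so that the error against any test $|f|\le1$ that is measurable in some $\Upsilon(\chi)$-coloring is at most $\delta$.

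Stop at the first coloring whose refinement moves the block averages by at most $\delta$ in norm. By orthogonality this takes at most $C/\delta^2$ steps. So the number of classes is bounded before $N$ is chosen, and
$$|\langle f,a-\bar a\rangle|\le C\delta\quad\text{for all }|f|\le1\text{ measurable in some }\Upsilon(\chi)\text{-coloring.}\tag{16}$$

**Part (a).** Take common $T$ and $\tilde T$, and redraw $T\cup\tilde T$ jointly. Every color involved has $p$-mass at least $1/N$, so a repetition has probability at most $CN\theta'$. The new violation is therefore at most the mean old violation of the redrawn pair, plus $C\delta\mu$.

The probability of any particular redrawn pair is at most its weight in (3) times a constant depending on $N$. The number of possible laws of the redrawn pair is also bounded in terms of $N$. Since $N\ll M$, constraint (3) makes $\Delta$ negligible.

Averaging (2) gives the bound on $\bar U$, since $R_j(T_j)=Y_j(T_j-\pi_j)_+$ is determined by the color and bucket up to $C\delta\mu$. A redraw increases the probability of a label by a factor at most $(1-\theta')^{-k}$, which bounds the means of $\bar P$ and $\bar U$. The mean surcharge changes by at most $C\delta\mu$, and for $a$ it is negligible by (1) and (4).

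**Part (b).** Apply (16) to the indicator that the difference in (b) is positive. This test needs only a number of colors exponential in the number of classes. Then use $\mathbb Es_j\le k\mu p_j$.

**Part (c).** Fix a band and let $c$ denote the weights of its lots. By linear programming duality, its optimal weight is
$$\min_{0\le\phi\le c}\Big\{\mathbb E\max_X\phi\cdot X+\sum_{\text{lots}}\mathbb E\big[(c-\phi)\cdot\text{bound}\big]\Big\}.\tag{17}$$
The maximum ranges over allocations of the available lots that lie in $\mathcal P$. Each $\phi$ depends only on what the bound of its lot is conditioned on. So jump weights depend on the bidder's label, and filler weights are constants.

Take a minimizer for the bounds $\bar a$. We modify it one bidder at a time, for the bidders with jump lots in the band. Each of her filler weights becomes $(\phi_e-\alpha c_e)_+$. Her jump weights become their conditional mean $\bar\phi$ given the class in a finer coloring, constructed below. The number of colors grows by a factor depending only on the parameters up to $\delta$.

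We show that each such step raises the first term of (17) by at most $C\delta\mu$. This suffices. Indeed $\langle c-\phi,\bar a\rangle=\langle c-\bar\phi,\bar a\rangle$, which is within $C\delta\mu$ of $\langle c-\bar\phi,a\rangle$ by (16). The changes to fillers cost $O(\alpha\Theta)$ over all bands. Each bidder has jumps in at most $C$ bands. So the new weights, used in (17) with the bounds $a$, prove (c).

*Few fillers matter.* Fix the other bidders' weights and this bidder's available fillers, and call this data $\omega$. Put $r=kK^2W/(\alpha\epsilon)$. Let $G_\omega(T,\phi)$ be the optimum, with the old filler weights, over allocations that give her either no jumps or at most $r$ fillers.

This is at most the unrestricted optimum with the old filler weights. It is at least the unrestricted optimum with the new ones. To see this, take a solution with more than $r$ of her fillers of positive new weight. Dropping her jumps loses at most $kK\mu$. Restoring the old filler weights gains at least $r\alpha\epsilon\mu/(KW)=kK\mu$.

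So it is enough to prove $\mathbb EG_\omega(T,\bar\phi(T))\le\mathbb EG_\omega(T,\phi(T))+C\delta\mu$.

*Bounded dimension.* For fixed $\omega$, consider the functions $j\mapsto G_\omega(T'+j,\phi)-G_\omega(\emptyset)$, as the other jumps $T'$ and the vector of jump weights $\phi$ vary. They take values in $[0,kK\mu]$. For $j\notin T'$, each has the form
$$\max\Big\{b,\ \max_{S:\,j\notin\operatorname{span}S}\big(\nu(S)-\mathrm{loss}(S+j)\big)\Big\},$$
and we use this formula for all $j$. Here $S$ ranges over independent sets of size at most $r+k$, the numbers $b$ and $\nu(S)$ do not depend on $j$, and $\mathrm{loss}$ is that of the other bidders in Fact 4. We claim that this class has pseudo-dimension bounded in terms of $r+k$.

Suppose a large set $I$ is shattered with thresholds $z_j$. For each $j\in I$, some function exceeds its threshold at $j$ only. For all but at most one $j$, the maximum at $j$ is then attained by a set $S_j$. For any other $j'\in I$, either $j'\in\operatorname{span}S_j$, or
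$$\mathrm{loss}(S_j+j')+z_{j'}>\mathrm{loss}(S_j+j)+z_j.\tag{18}$$

Consider a sequence in which each $S_j$ spans all later elements. Since $j\notin\operatorname{span}S_j$, the sequence is independent. All of it but the first element lies in one span, so its length is at most $r+k+1$.

By Ramsey's theorem and pigeonhole, we may therefore shrink $I$ so that (18) holds for all ordered pairs and $|I|=|S_j|+2$ for every $j$. Choose $j$ to minimize $\mathrm{loss}(I-j)-z_j$. For every other $j'\in I$,
$$\mathrm{loss}(S_j+j')+\mathrm{loss}(I-j')>\mathrm{loss}(S_j+j)+\mathrm{loss}(I-j).$$
This contradicts Fact 4 for the sets $S_j+j$ and $I-j$, and proves the claim.

*The finer coloring.* Put $G=\mathbb E_\omega G_\omega$. Averaging over $\omega$ does not increase Rademacher complexity. By Fact 6, contraction and symmetrization, some sample of bounded size estimates all $L_1$ distances, under the law proportional to $p$, between the functions $j\mapsto G(T'+j,\phi)$. So these functions have a net of bounded size at any fixed accuracy. Refine the coloring by the rounded values of the functions in the net.

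Let $T^*$ be a redraw of $T$ within the finer colors. Redraw one item at a time, and sum over a grid of weight vectors. If the net is fine enough, this gives
$$\mathbb E\sup_\phi|G(T,\phi)-G(T^*,\phi)|\le\delta\mu .$$
Given the finer class, $T$ and $T^*$ are independent, and $G$ is convex in $\phi$. So Jensen's inequality gives $\mathbb EG(T^*,\bar\phi(T))\le\mathbb EG(T^*,\phi(T))$. Replacing $T^*$ by $T$ on both sides finishes the proof. ∎

## D Proof of Lemma 4

Take $L$ large in terms of $W,k,\zeta$, and then $\psi>0$ small. Put $\kappa=L^3$ and $\gamma=\psi/L^2$. Let $c$ denote the weights and $y$ the base caps. Let $X^\circ$ maximize
$$\mathbb E[c\cdot X]-\frac L2\sum_i\mathbb E\big\|(\bar X_i^{\rm base}-y_i)_+\big\|_2^2,$$
subject to the label caps, to $\mathbb E[X_e\mid\sigma]\le b_e(\sigma)$, and to $X_e\le\kappa b_e(\sigma)$.

Dualize the first two families of constraints. We obtain multipliers $\lambda\ge0$, equal to $L(\bar X^\circ-y)_+$ on base lots. At every profile, $X^\circ$ maximizes $\phi\cdot X$, where $\phi=c-\lambda$, over $\mathcal P$ with $X_e\le\kappa b_e(\sigma)$. Call this maximum $F$.

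A base lot with $\lambda>c$ would get no allocation, which forces $\lambda=0$. So $\lambda\le c$ on base lots, and cutting $X^\circ$ down to the base caps loses at most $W^2\mathfrak m/L$. By complementary slackness,
$$\mathbb E[c\cdot X^*]-\mathbb E[c\cdot X^\circ]\le\mathbb E[\phi\cdot X^*]-\mathbb EF.$$

It remains to bound the right side. We may replace $\phi$ by $\phi_+$, and assume that $X^*$ uses only lots of positive weight. Condition on $\sigma$, and let $\mathfrak m$ and $b_e$ denote the conditional quantities. Let $\omega$ consist of the labels and base weights. Then $\mathbb EF\le W\mathfrak m$, and each filler weight $\phi_e$ is a constant.

**Stability.** Compare two base vectors of one bidder, and write $\mathrm d$ for differences. Optimality at every profile gives $\mathrm d\phi\cdot\mathrm d\bar X^\circ\ge0$. Hence
$$\|\mathrm d\lambda\|_2^2/L\le\mathrm d\lambda\cdot\mathrm d\bar X^\circ\le\mathrm dc\cdot\mathrm d\bar X^\circ\le\|\mathrm dc\|_1.\tag{19}$$

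**Dual prices.** Let $\hat r_i(\vartheta)=\int_0^\infty\operatorname{rank}_i\{j:\vartheta_j\ge z\}\,dz$. This is the largest $\vartheta$-weight of an independent set. At each $\omega$, duality gives $\beta_j\in[0,W]$ and $\vartheta_{ij}\ge0$ with $\vartheta_{ij}+\beta_j\ge\phi$ on all lots other than fillers, and
$$F=\sum_j\beta_j+\sum_i\hat r_i(\vartheta_i)+\kappa\sum_eb_e(\phi_e-\vartheta_{ij}-\beta_j)_+ .$$
Let $\hat\beta_j$ be the least multiple of $1/L$ greater than $\beta_j$.

**A short summary of the prices.** Select each item with probability $\psi$. On each pair whose item is selected, sample at most one filler, taking $e$ with probability $L^2b_e/\psi$. Each $e$ is then sampled with probability $L^2b_e$, independently across the items of any one bidder. Let $\mathcal H$ consist of the sample and of $\hat\beta_j$ for the items that occur in it.

The mutual information of $\mathcal H$ and $\omega$ is at most $\sum_j\min(\psi,L^2b(j))\,\mathrm{Ent}(\hat\beta_j)$, where $b(j)$ is the sum of $b_e$ on item $j$. At most $L\,\mathbb EF/\sqrt\psi$ items have $\Pr[\beta_j\ge1/L]\ge\sqrt\psi$, and each has bounded entropy. The other items have entropy $o(1)$ as $\psi\to0$. So the mutual information is $o(\mathfrak m)$.

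Let $\tilde\vartheta_{ij}$ be the largest $z\ge0$ such that $j$ is spanned by bidder $i$'s sampled fillers $e'$ with $\phi_{e'}-\hat\beta_{j(e')}\ge z$, or zero if there is none. This is a function of $\mathcal H$. Only sampled fillers can raise the rank of a level set of $\vartheta_i$, so
$$\mathbb E\sum_i\big(\hat r_i(\vartheta_i\vee\tilde\vartheta_i)-\hat r_i(\vartheta_i)\big)\le L^2\,\mathbb E\sum_eb_e(\phi_e-\vartheta_{ij}-\beta_j)_+\le\mathbb EF/L.\tag{20}$$

Fix $\omega$, $i$ and $z$, and consider only the fillers with $\phi_e-\hat\beta_j\ge z$. By independence, the sum of $L^2b_e\Pr[j(e)\text{ is not spanned by the sample}]$ is at most the expected number of sampled elements not spanned by the others. That is at most the expected rank of the sample. Integrating over $z$ and using (20),
$$\mathbb E\sum_eb_e(\phi_e-\tilde\vartheta_{ij}-\hat\beta_j)_+\le2\,\mathbb EF/L^2.$$

Let $\tilde\beta$ be the coordinatewise minimum of $L$ further copies of $\beta$, drawn independently given $\mathcal H$. Summing the last bound over the copies gives
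$$\mathbb E\sum_eb_e(\phi_e-\tilde\vartheta_{ij}-\tilde\beta_j)_+\le(2\,\mathbb EF+\mathfrak m)/L.\tag{21}$$
The $L+1$ copies of $\beta$ are exchangeable, so
$$\mathbb E\sum_j(\tilde\beta_j-\beta_j)_+\le\mathbb EF/L.\tag{22}$$

**Comparison.** By Fact 2, take a copy $\omega'$ of $\omega$ that is independent of $(\mathcal H,\tilde\beta)$. Evaluate $X^*(\omega')\in\mathcal P$ against the prices $\beta\vee\tilde\beta$ and $\vartheta\vee\tilde\vartheta$:
$$\phi(\omega)\cdot X^*(\omega')\le\sum_j(\beta_j\vee\tilde\beta_j)+\sum_i\hat r_i(\vartheta_i\vee\tilde\vartheta_i)+\sum_e(\phi_e-\tilde\vartheta_{ij}-\tilde\beta_j)_+X_e^*(\omega').$$
In the last sum the two factors are independent, and $\mathbb EX^*_e\le b_e$. By (20)–(22), the right side has mean at most $\mathbb EF+O(W\mathfrak m/L)$.

Finally, $\mathbb E[(\phi(\omega')-\phi(\omega))\cdot X^*(\omega')]=o(\mathfrak m)$. A changed label costs at most $W$ times its number of lots of positive weight, and Fact 2 bounds the total by $o(\mathfrak m)$. For base lots, Fact 2 gives $\mathbb E\|\mathrm dc\|_1=o(\mathfrak m)$. Then (19) and Cauchy–Schwarz give the same bound for $\mathrm d\lambda\cdot X^*$.

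Averaging over $\sigma$ proves the lemma. ∎

## E Proof of Lemma 5

Scale $\tilde X$ by $1-\zeta$. Consider one of the two matroids that define $\mathcal P$. The least mass that must be removed from a vector $Z$ to enter its polytope is $\mathrm{ex}(Z)=\max_S(Z(S)-\operatorname{rank}S)$. This function is convex.

A nonnegative constant, or a variable in $[0,\gamma]$, is dominated in convex order by $\gamma$ times a Poisson variable with the matching mean. So we may take $Z_e=\gamma\,\mathrm{Poisson}((1-\zeta)x_e/\gamma)$.

The maximum is attained at the span of an independent set $B$ contained in the support of $Z$. For a fixed $B$ we have $x(\operatorname{span}B)\le|B|$. Also $(e^\zeta-1)(1-\zeta)\le\zeta-\zeta^2/2$. Hence
$$\mathbb E\Big[\mathbf 1(B\subseteq\operatorname{supp}Z)\,e^{(\zeta/\gamma)(Z(\operatorname{span}B)-|B|)}\Big]\le\prod_{e\in B}\Big(\frac{x_e}\gamma\, e^{\zeta-\zeta^2/(2\gamma)}\Big).$$

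Sum over $B$ and apply Jensen's inequality. This gives $\mathbb E\,\mathrm{ex}(Z)\le\|x\|_1\,e^{\zeta-\zeta^2/(2\gamma)}/\zeta$, which is at most $\zeta\|x\|_1$ for small $\gamma$. Remove the excess for both matroids. ∎

## References

- [AB99] M. Anthony, P. Bartlett. *Neural Network Learning: Theoretical Foundations.* 1999.
- [BDH20] S. Behnezhad, M. Derakhshan, M. Hajiaghayi. Stochastic matching with few queries: $(1-\epsilon)$ approximation. STOC 2020.
- [BGN17] M. Babaioff, Y. Gonczarowski, N. Nisan. The menu-size complexity of revenue approximation. STOC 2017.
- [BILW14] M. Babaioff, N. Immorlica, B. Lucier, S. M. Weinberg. A simple and approximately optimal mechanism for an additive buyer. FOCS 2014.
- [BLM13] S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities.* 2013.
- [CDW12] Y. Cai, C. Daskalakis, S. M. Weinberg. Optimal multi-dimensional mechanism design: reducing revenue to welfare maximization. FOCS 2012.
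- [CFLP00] R. Carr, L. Fleischer, V. Leung, C. Phillips. Strengthening integrality gaps for capacitated network design and covering problems. SODA 2000.
- [CH13] Y. Cai, Z. Huang. Simple and nearly optimal multi-item auctions. SODA 2013.
- [CHMS10] S. Chawla, J. Hartline, D. Malec, B. Sivan. Multi-parameter mechanism design and sequential posted pricing. STOC 2010.
- [CM16] S. Chawla, J. B. Miller. Mechanism design for subadditive agents via an ex-ante relaxation. EC 2016.
- [COZ22] Y. Cai, A. Oikonomou, M. Zhao. Computing simple mechanisms: lift-and-round over marginal reduced forms. STOC 2022.
- [CZ17] Y. Cai, M. Zhao. Simple mechanisms for subadditive buyers via duality. STOC 2017.
- [DDT14] C. Daskalakis, A. Deckelbaum, C. Tzamos. The complexity of optimal mechanism design. SODA 2014.
- [DW12] C. Daskalakis, S. M. Weinberg. On optimal multi-dimensional mechanism design. arXiv:1112.4006.
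- [FGL15] M. Feldman, N. Gravin, B. Lucier. Combinatorial auctions via posted prices. SODA 2015.
- [FK99] A. Frieze, R. Kannan. Quick approximation to matrices and applications. *Combinatorica*, 1999.
- [GP13] M. Gupta, R. Peng. Fully dynamic $(1+\epsilon)$-approximate matchings. FOCS 2013.
- [HKM11] J. Hartline, R. Kleinberg, A. Malekian. Bayesian incentive compatibility via matchings. SODA 2011.
- [KMS+19] P. Kothari, D. Mohan, A. Schvartzman, S. Singla, S. M. Weinberg. Approximation schemes for a unit-demand buyer with independent items via symmetries. FOCS 2019.
- [LLW26] B. Liu, Z. Liu, Z. Wang. Optimal multi-item auctions with i.i.d. values. arXiv:2610.11051.
- [LSX26] T. Lin, Y. Shi, H. Xie. Computing near-optimal auctions with linear-size menus. arXiv:2612.30903.
- [LY13] X. Li, A. C. Yao. On revenue maximization for selling multiple independently distributed items. *PNAS*, 2013.
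- [Mur03] K. Murota. *Discrete Convex Analysis.* 2003.
- [Mye81] R. Myerson. Optimal auction design. *Mathematics of Operations Research*, 1981.
- [O'D14] R. O'Donnell. *Analysis of Boolean Functions.* 2014.
- [RT12] P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012.
- [Sch03] A. Schrijver. *Combinatorial Optimization.* 2003.
- [SM26] Settling the query complexity of weighted stochastic matching. arXiv:2612.26918.
- [Yan11] Q. Yan. Mechanism design via correlation gap. SODA 2011.
- [Yao15] A. C. Yao. An $n$-to-1 bidder reduction for multi-item auctions and its applications. SODA 2015.
- [Zin03] M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. ICML 2003.
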